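\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cL{\mathcal{L}}
\newcommand\bA{\mathbf{A}}
\newcommand\bG{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\bJ{\mathbf{J}}
\newcommand\bV{\mathbf{V}}
\newcommand\bZ{\mathbf{Z}}
\DeclareMathOperator{\irr}{Irr}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\title{Generalized DFTs of border exponent one\\ for all finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every finite group $G$ has a generalized Discrete Fourier Transform (DFT) of border complexity $O(|G|^{1+\epsilon})$, for every $\epsilon>0$. That is, circuits of this size compute it to any accuracy, and the size does not depend on the accuracy. The bases must be chosen for the purpose: for arbitrary bases we show that the known exponent $\omega/2$ is optimal, where $\omega$ is the exponent of matrix multiplication.
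\end{abstract}

\section{Introduction}

Let $G$ be a finite group, and choose a basis for each of its irreducible complex representations. The resulting \emph{generalized DFT} is the linear map
\[f=\sum_{g\in G}f_g\,g\quad\longmapsto\quad\bigoplus_{\rho\in\irr(G)}\ \sum_{g\in G}f_g\,\rho(g).\]
The basic question about these maps is whether every group has one that can be computed in $|G|^{1+o(1)}$ operations, as cyclic groups do. Umans \cite{Uma} reached exponent $\omega/2$ for all groups. He asked whether the dependence on $\omega$ can be removed, or whether exponent one would force $\omega=2$. The question has since become sharper, because $\omega\le 9/4$ has been proved \cite{OA1} and a matching lower bound has been announced \cite{OA2}. If $\omega=9/4$, then no progress on matrix multiplication will bring that algorithm below exponent $9/8$.

We obtain exponent one for all finite groups, in the sense of border complexity (Theorem~\ref{thm:main}). For suitable bases, the DFT matrix is a limit of matrices computed by circuits with $O(|G|^{1+\epsilon})$ gates. Only the constants in the circuit change as the error tends to zero. We also show that if the bases are prescribed arbitrarily, then exponent $\omega/2$ is optimal, with or without limits (Theorem~\ref{thm:lower}). So for border complexity both of Umans's alternatives occur, and which one depends on who chooses the bases.

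We do not obtain exponent one for exact circuits. A limit is taken in a single step, Lemma~\ref{lem:invert}, and everything else is exact. The circuits are non-uniform and their constants are unbounded, so we make no claim about bit complexity.

The main difficulty lies in groups of Lie type of bounded rank, such as $E_8(q)$ and the Suzuki groups, where every proper subgroup has polynomially large index. For these we do not recurse on subgroups. We express the matrix coefficients of all irreducible representations, up to small dense changes of coordinates, as exponential sums with $O(\log|G|)$ bits of summation variables. A recent algorithm for such sums then lets us compute $A_\rho^*\rho(f)A_\rho$ for certain invertible matrices $A_\rho$. To turn this into a DFT we must multiply by $(A_\rho^*A_\rho)^{-1}$, and this is where the limit is used.

\subsection{Past and related work}

Fast DFTs for general groups begin with Beth \cite{Bet}, Clausen \cite{Cla}, and Diaconis and Rockmore \cite{DR}; see \cite[Chapter~13]{BCS}. Exponent one is classical for symmetric groups \cite{Cla} and supersolvable groups \cite{Bau}. It was recently obtained for solvable groups and for $\mathrm{SL}_2(\F_q)$ \cite{QL}. For all groups, Hsu and Umans \cite{HU} improved the bound of Beth and Clausen, and the best published exponent is the $\omega/2$ of \cite{Uma}. We know of no better published bound for border complexity.

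Our proof uses the classification of finite simple groups and two recent preprints, stated in Section~\ref{sec:black}: the bound $1/2$ on the dual exponent of matrix multiplication \cite{Uzn,ABZ}, and the subexponential circuits for sums of local products from \cite{RC}. The reduction in Section~\ref{sec:strategy} is built from known techniques, namely Clifford theory, as in \cite{Bet,Roc}, and separation of variables \cite{Cla,MR}. Looking for a representation of a unipotent subgroup that occurs with small multiplicity is the idea behind Kawanaka's generalized Gelfand--Graev representations \cite{Kaw}. We prove a weaker statement that holds in every characteristic. Other sources are credited where they are used.

\section{Preliminaries}

Each gate of a \emph{linear circuit} computes $\alpha x+\beta y$, where $x,y$ are earlier values and $\alpha,\beta\in\C$ are constants. The \emph{border complexity} of a matrix is the least $S$ such that the matrix is a limit of matrices computed with $S$ gates. We call this its \emph{cost}. Cost is subadditive under composition and direct sum. By Fourier inversion and transposition, an inverse DFT costs at most $O(|G|)$ more than the DFT \cite[Corollary~13.40]{BCS}; transposition commutes with limits. The DFT of an abelian group $A$ costs $O(|A|\log|A|)$.

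We write $d_\rho$ for the dimension of a representation $\rho$ and $\chi_\rho$ for its character. Functions on a group are extended linearly to the group algebra.

\subsection{Two algorithms used as black boxes}\label{sec:black}

\begin{theorem}[{\cite[Corollary 1.2]{Uzn}; see also \cite{ABZ}}]\label{thm:thin}
For every $\epsilon>0$, an $N\times N$ matrix can be multiplied by an $N\times\lceil\sqrt N\rceil$ matrix in $O(N^{2+\epsilon})$ operations.
\end{theorem}

Taking vectors $\lceil k\rceil$ at a time, we can therefore apply a fixed $k^2\times k^2$ matrix to a list of vectors of total length $\ell$ at cost
\begin{equation}\label{eq:dense}
O\bigl((k^4+k\ell)\,k^{\epsilon}\bigr).
\end{equation}

\begin{theorem}[{\cite[Corollary 37 and the discussion after it]{RC}}]\label{thm:csp}
Let $S_1,\dots,S_m\subseteq\{1,\dots,\ell\}$ have at most $k$ elements each. The polynomial
\[\sum_{x\in\{0,1\}^\ell}\ \prod_{c=1}^m g_c(x|_{S_c})\]
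in the indeterminates $g_c(y)$ has an arithmetic circuit over $\Z$ of size $2^{O(km/\sqrt{\log(2+m)})}+O(m2^k+\ell)$.
\end{theorem}

\section{General strategy: reduction to simple groups}\label{sec:strategy}

We work with \emph{twisted group algebras} $\bigoplus_{g\in G}\C u_g$, which are associative algebras in which $u_gu_h$ is a nonzero multiple of $u_{gh}$. They are semisimple, and their DFTs are defined as before. An automorphism is \emph{monomial} if it permutes the lines $\C u_g$.

Fix irreducible matrix representations $\lambda$ of such an algebra, one in each equivalence class. For an automorphism $\phi$, let $\lambda^\phi$ be the one equivalent to $\lambda\circ\phi$. Let $V_{\lambda,\phi}$ be a matrix with
\[\lambda(\phi(b))=V_{\lambda,\phi}\,\lambda^\phi(b)\,V_{\lambda,\phi}^{-1}\quad\text{for all }b.\]
It is unique up to a scalar.

\begin{definition}
A twisted group algebra of $N$ is \emph{$\kappa$-good} if its representations can be chosen so that the DFT costs at most $\kappa|N|$, and so does the map $(M_\lambda)_\lambda\mapsto(M_\lambda V_{\lambda,\phi})_\lambda$ for each monomial automorphism $\phi$. Here $M_\lambda$ is a $d_\lambda\times d_\lambda$ matrix.
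\end{definition}

\subsection{The normal subgroup reduction}

\begin{theorem}\label{thm:normal}
Let $\cA$ be a twisted group algebra of $G$. Let $N$ be a normal subgroup, and suppose that its span $\cB$ is $\kappa$-good. Then some DFT of $\cA$ can be computed at cost $(2\kappa+1)|G|$, plus the cost of DFTs of twisted group algebras of subgroups of $G/N$. These algebras have total dimension $|G|$, and their DFTs may use any bases.
\end{theorem}

\begin{proof}
Write $f=\sum_x f_xu_x$, where $f_x\in\cB$ and $x$ runs over a transversal of $N$. Let $V_{\lambda,x}$ be the matrix attached to the automorphism $b\mapsto u_xbu_x^{-1}$. We compute all the matrices $\lambda(f_x)V_{\lambda,x}$ at cost $2\kappa|G|$.

Let $\mathcal O$ be an orbit of $G/N$ on $\irr(\cB)$, with members of dimension $d$. The sum $e$ of their central idempotents is central in $\cA$. Identify the block of $\lambda$ in $\cB$ with $\C^{d\times d}$, and put $w_{\lambda,x}=V_{\lambda,x}^{-1}u_x$. Then
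\[ef=\sum_{\lambda\in\mathcal O}\sum_x\bigl(\lambda(f_x)V_{\lambda,x}\bigr)\,w_{\lambda,x}.\]
By the definition of $V_{\lambda,x}$, each $w_{\lambda,x}$ commutes with the diagonal copy of $\C^{d\times d}$ in $e\cB$. So $e\cA=\C^{d\times d}\otimes\mathcal C$, where the algebra $\mathcal C$ has basis $(w_{\lambda,x})$.

The product $w_{\lambda,x}w_{\lambda',x'}$ is zero unless $\lambda'=\lambda^x$. In that case it is a nonzero multiple of $w_{\lambda,xx'}$. Fix $\lambda_0\in\mathcal O$. The $w_{\lambda_0,x}$ with $\lambda_0^x=\lambda_0$ span a twisted group algebra $\mathcal D$ of the stabilizer of $\lambda_0$ in $G/N$. Choosing one basis element leading from $\lambda_0$ to each $\lambda$ identifies $\mathcal C$ with the $|\mathcal O|\times|\mathcal O|$ matrices over $\mathcal D$. This identification only permutes and rescales coordinates. It remains to compute $d^2|\mathcal O|^2$ DFTs of $\mathcal D$, and their total dimension is $\dim e\cA$.
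\end{proof}

\subsection{Minimal normal subgroups}

A minimal normal subgroup is elementary abelian or a power of a nonabelian simple group.

\begin{lemma}\label{lem:abelian}
Every twisted group algebra of a nontrivial elementary abelian $p$-group $N$ is $O(\log|N|)$-good.
\end{lemma}

\begin{proof}
Commutators of the $u_g$ define an alternating form on $N$. Putting it in standard form identifies the algebra with $\C[\Z/p]^{\otimes a}\otimes(\C^{p\times p})^{\otimes b}$. Up to scalars, the $u_g$ become tensor products of group elements and Pauli matrices $X^iZ^j$, where $X$ is the cyclic shift and $Z$ is the diagonal matrix of $p$-th roots of unity. So the DFT consists of $a+b$ rounds of cyclic DFTs of length $p$.

Each $V_{\lambda,\phi}$ normalizes the group of scalar multiples of tensor products of Pauli matrices. Modulo that group, the normalizer is $\mathrm{Sp}_{2b}(\F_p)$. Elements over the parabolic subgroup that preserves the diagonal Pauli matrices are monomial matrices. By the Bruhat decomposition for this parabolic, $V_{\lambda,\phi}$ is a product of two monomial matrices and a cyclic DFT on some of the $b$ factors.
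\end{proof}

\begin{lemma}\label{lem:power}
Let $S$ be a nonabelian simple group with universal cover $\widetilde S$. If $\C[\widetilde S]$ is $\kappa$-good, with $\kappa\ge1$, then every twisted group algebra of $N=S^k$ is $O(\kappa\log|N|)$-good.
\end{lemma}

\begin{proof}
The algebra is the summand of $\C[\widetilde S^k]$ belonging to a character of the center. So it is a tensor product of $k$ summands of $\C[\widetilde S]$, and we use tensor products of the given representations. A monomial automorphism induces an automorphism of $S^k$. It agrees with the lift of that automorphism to $\widetilde S^k$, because $\widetilde S^k$ is perfect. The lift permutes the factors and applies an automorphism of $\widetilde S$ to each. Both required maps can therefore be computed one factor at a time, at cost $O(k\kappa|Z(\widetilde S)||N|)$. Finally, $|Z(\widetilde S)|=O(\log|S|)$ by the classification.
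\end{proof}

\begin{lemma}\label{lem:chain}
For large $m$, let $G$ be the universal cover of the alternating group $A_m$ or of a simple classical group of rank $m$. Then $\C[G]$ is $m^{O(1)}|G|^{O(1/m)}$-good.
\end{lemma}

\begin{proof}
There is a chain $1=G_0\le G_1\le\dots\le G$ of length at most $m$, with indices at most $I=|G|^{O(1/m)}$, that has two properties. First, every element of $G$ is a product of $m^{O(1)}$ elements, each of which lies in some $G_j$ and centralizes $G_{j-3}$ (read as $1$ for $j<3$). Second, every automorphism is an inner automorphism composed with one that preserves the chain.

For $A_m$, take the preimages of the $A_j$. Use the center, the lifts of order three of the cycles $(j-2,\,j-1,\,j)$, and conjugation by $(1,2)$. For a classical group, order the nodes of the relative Dynkin diagram starting from the branched or multiple end, if there is one. Let $G_j$ be generated by the rank-one subgroups of the first $j+2$ nodes. The first property follows from the Bruhat decomposition. The second follows from the description of automorphisms in \cite{Ste}, using inverse transpose as the graph automorphism of $\mathrm{SL}$.

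Choose bases in which each representation of $G_j$ restricts to a block-diagonal sum of the chosen representations of $G_{j-1}$. A multiplicity in a restriction is at most the index. So by Schur's lemma, each factor in the first property is represented by matrices with at most $I^3$ nonzero entries per row. Multiplying a DFT by a group element thus costs $m^{O(1)}I^3|G|$. The same holds in each $G_j$, and summing over cosets at each level gives a DFT of cost $m^{O(1)}I^4|G|$.

Suppose that $\phi$ preserves the chain, and that $\lambda\in\irr(G_j)$ restricts to $\bigoplus_i\mu_i$. Then $(\bigoplus_iV_{\mu_i,\phi})^{-1}V_{\lambda,\phi}$ intertwines two block-diagonal representations of $G_{j-1}$, so it has at most $I$ nonzero entries per row. By induction $V_{\lambda,\phi}$ is a product of at most $m$ such matrices.
\end{proof}

This leaves the groups of Lie type of bounded rank.

\section{Local matrices}

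In this section and the next, every object is a member of a sequence along which a parameter $n$ tends to infinity. The symbols $O$ and $o$ refer to this sequence, and $a\lesssim b$ means $a\le2^{o(n)}b$. To prove such a bound, it is enough to show that every subsequence has a further subsequence on which it holds. So we pass to subsequences freely. When several objects occur for one value of $n$, we obtain a uniform bound by following the most costly one.

\begin{definition}
A function $K$ on strings of $O(n)$ bits is \emph{local} if
\[K(x)=\sum_{y\in\{0,1\}^{O(n)}}\ \prod_c g_c(x,y),\]
where the $g_c$ are arbitrary complex functions, $g_c$ depends on only $k_c$ of the bits, $\max_ck_c=o(n)$, and $\sum_ck_c=O(n)$. A set is local if its indicator is. A map is local if its graph is. A matrix is local if it is local as a function of its two indices.
\end{definition}

Local functions are closed under summing out variables and under products of $O(1)$ factors, hence under substitution of local maps. They are also closed under linear combinations of $O(1)$ terms: sum over a selector that is read by every factor. A map is local if it is computed by a Boolean circuit with $O(n)$ wires whose gates are arbitrary functions with $o(n)$ inputs and outputs.

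\subsection{Arithmetic is local}

\begin{lemma}\label{lem:arith}
\begin{enumerate}
\item For integers of $O(n)$ bits, addition, multiplication, comparison and division with remainder are local. So is the function $x\mapsto z^x$, for any $z\in\C$.
\item Let $\mathbb K=\F_p(u)$ have $2^{O(n)}$ elements, written as polynomials in $u$. Then addition, multiplication, every additive character and every automorphism of $\mathbb K$ are local.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be $\Z$ or $\F_p[u]$. The \emph{length} of an element is its number of bits or coefficients. Consider a polynomial map over $R$ with $O(k)$ inputs and outputs of length $O(h)$. Assume that $k,h\to\infty$, and that $kh$ coefficients occupy $O(n)$ bits. Such a map is local. To see this, choose coprime moduli of length $O(\log h)$ and total length $O(h)$ whose residues determine the outputs. One gate for each input computes its residues. One gate for each modulus computes the whole map modulo that modulus. One gate for each output performs Chinese remaindering. We call this the \emph{basic step}.

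For the first part, cut two integers into digits of about $\sqrt n$ bits, convolve the digit sequences by the basic step, and propagate the carries. For division, sum over the quotient and check the answer. The function $z^x$ is a product over the bits of $x$.

Let $e=[\mathbb K:\F_p]$. If $e$ is bounded, the second part follows from the first, so let $e\to\infty$. Then a coefficient has $o(n)$ bits, which takes care of addition and additive characters. Multiplication and reduction of polynomials are done as for integers, with digits of length about $\sqrt e$.

For automorphisms, it suffices to convert between the expansions in two generators $u,u'$ of $\mathbb K$. We use a bivariate intermediate form, as algorithms for modular composition do \cite{NSSV}. Put $h=\lceil e^{1/3}\rceil$. At most $hp^{h^2}$ elements $v$ make the monomials $u^iv^j$, $0\le i,j<h$, linearly dependent. So some generator $v$ makes them independent for both $u$ and $u'$, and it is enough to convert between $u$ and $v$.

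Let $l=\lceil e/h^2\rceil+1$, and choose $b_1,\dots,b_l\in\mathbb K$ at random. A fixed nonzero linear form kills all the $u^iv^jb_k$ with probability $p^{-h^2l}<p^{-e}$. So for some choice the map
\[(a_{ijk})\longmapsto\sum_{i,j,k} a_{ijk}u^iv^jb_k\]
is onto $\mathbb K$. Cut the $u$-expansion of each $v^jb_k$ into digits of length $h$. Computing the $u$-expansion of the sum then amounts to applying a fixed matrix over $\F_p[u]$ to $O(e/h)$ polynomials of length $h$, adding overlapping digits, and reducing. This is local by the basic step. By symmetry so is the $v$-expansion. Summing over all arrays $(a_{ijk})$ gives a constant multiple of the indicator of the graph of the conversion.
\end{proof}

\subsection{Applying a local matrix}

\begin{theorem}\label{thm:local}
A local matrix with at most $N$ nonzero rows and at most $N$ nonzero columns has a linear circuit of size $\lesssim N$.
\end{theorem}

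\begin{proof}
We first make the indices dense. Take $2N\le2^\nu<4N$, and a prime $r$ of $O(n)$ bits that exceeds $2^\nu$ and all indices. The maps $x\mapsto((\alpha x+\beta)\bmod r)\bmod2^\nu$ are local and form a universal hash family \cite{CW}. A random one separates a given nonzero row from all the others with probability at least $1/2$. So there are $O(n)$ of them such that every nonzero row, and likewise every nonzero column, is isolated by at least one. Summing rows and columns over the fibers of two such maps gives a local $2^\nu\times2^\nu$ matrix, and the given matrix is partitioned into $O(n^2)$ submatrices of these. We may therefore assume that the matrix $K$ is indexed by $\{0,1\}^\nu$.

Choose $B=o(n)$ that is at least $\sqrt n$ and at least every $k_c$. Split the row index $x$ and the column index $y$ into $t=O(n/B)$ blocks in all, of at most $B$ bits each. Give each block its own set of indeterminates, and put
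\[P=\sum_{x,y}K(x,y)\prod_i\xi_{i,x_i}\prod_j\zeta_{j,y_j}.\]
After merging factors and adding trivial ones, this is a specialization of the sum in Theorem~\ref{thm:csp} with $k=2B$ and $m=\Theta(n/B)\to\infty$. So $P$ has an arithmetic circuit of size $S=2^{o(n)}$, which we take to have fan-in two.

We now cut this circuit, as in depth reduction \cite{VSBR}. Expand it as a sum over parse trees, which keep one child of each addition and both children of each multiplication. Trees that do not contain exactly one variable from each block contribute zero in total. Each remaining tree has a \emph{type}: the binary tree, with leaves labeled by the blocks, that records the order in which its variables are multiplied together. There are $t^{O(t)}=2^{o(n)}$ types.

Let $j\to\infty$ so slowly that $S^j=2^{o(n)}$, and put $h=\lceil t/j\rceil+1$. In each type, repeatedly cut off a lowest node that has at least $h$ remaining leaves. This makes at most $j$ cuts, and every piece has fewer than $2h$ leaves. Once we fix the type and the multiplication gate at each cut node, the parts of the parse tree in different pieces vary independently. Their sum is then a product with one factor for each piece.

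Thus $K$ is a sum of $2^{o(n)}$ matrices, each of which is a Kronecker product after reordering the blocks. Every factor has at most $2^{2hB}=2^{o(n)}$ entries. Apply such a product one factor at a time, beginning with the factors that shorten the vector. No intermediate vector is longer than $2^\nu$, so the cost is $\lesssim N$.
\end{proof}

\section{Groups of Lie type of bounded rank}

Let $G=\bG^F$, where $\bG$ is a simply connected simple algebraic group in characteristic $p$ and $F$ is a Steinberg endomorphism. We fix the type, including the twisting, and let $n=\log_2|G|\to\infty$. The Suzuki and Ree groups are included. Let $q$ be the usual parameter of $F$, which is a power of $\sqrt p$. Let $W$ be the Weyl group, let $T_w$ ($w\in W$) be the finite maximal tori, and let $U=\mathbf U^F$ be the standard Sylow $p$-subgroup. Then $|G|=\Theta(|T_w||U|^2)$ for every $w$.

\begin{theorem}\label{thm:lie}
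The algebra $\C[G]$ is $2^{o(n)}$-good.
\end{theorem}

Call a variety or morphism \emph{bounded} if it is given by $O(1)$ polynomials of degree $O(1)$ in $O(1)$ variables. We realize $\bG$ as a bounded matrix group. Both $F$ and every automorphism of $G$ are given by a bounded morphism composed with a field automorphism \cite{Ste}. All this takes place over a field $\mathbb K$ of size $2^{O(n)}$, which we replace by an extension of bounded degree when needed. By Lemma~\ref{lem:arith}, the sets $G$, $U$ and $T_w$, the group operations and all automorphisms are local.

Call an element of $\C[G]$, or an indexed family of elements, local if its coefficient function is. A product of $O(1)$ local elements is local. When a group element appears in an exponent, we read its encoding as a nonnegative integer. We fix $z\in\C$ outside the finitely many values excluded below. For $H=G$ or $H=U$, the element
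\[c_H=\sum_{x,g\in H}z^g\,xgx^{-1}\]
is local and central. Its eigenvalues on the irreducible representations of $H$ are distinct polynomials in $z$, so we may assume that they are distinct numbers.

\subsection{Basic Deligne--Lusztig theory}

For each character $\theta$ of $T_w$ there is a virtual character $R_w^\theta$ of $G$. We use the following facts \cite{DL,Car,GM}. They also hold for Levi subgroups.

\begin{enumerate}
\item[(D1)] $R_w^\theta(g)=\sum_{t\in T_w}\theta(t)\Lambda_w(t,g)$, where
\[\Lambda_w(t,g)=\frac1{|C_t|}\sum_{v\in C_t\text{ unipotent}}Q_t(v)\cdot\#\{x\in G:x^{-1}gx=tv\}.\]
Here $C_t$ is the group of $F$-fixed points of the connected centralizer of $t$, and $Q_t$ is its Green function for $T_w$. In particular, $R_w^\theta|_U$ does not depend on $\theta$.
\item[(D2)] $\langle R_w^\theta,R_w^{\theta'}\rangle$ is the number of elements of the Weyl group of $T_w$ that carry $\theta$ to $\theta'$. Pairs $(w,\theta)$ in different geometric conjugacy classes give virtual characters with no common constituent. A geometric class contains at most $|W|^2$ pairs.
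\item[(D3)] The regular character is $|W|^{-1}\sum_{w,\theta}R_w^\theta(1)R_w^\theta$.
\item[(D4)] Write $|U|=q^N$. Then $R_w^\theta(1)=f_w(q)$ for a real polynomial $f_w$ of degree $N$ that depends only on the type and on $w$. Its roots are roots of unity and $f_w(0)=1$. Its leading coefficient is $(-1)^{a+b}$, where $a$ and $b$ are the $F$-ranks of the group and of the torus.
\end{enumerate}

The function $\Lambda_w$ is local. Indeed, $C_t$ and $Q_t$ depend only on the set of roots that are trivial on $t$. This partitions $T_w$ into $O(1)$ local sets. Each $C_t$ has $O(1)$ unipotent classes, so on each of these sets $\Lambda_w$ is a linear combination of $O(1)$ of the counts in (D1).

\subsection{Small constituents}

\begin{lemma}\label{lem:small}
There is a set $\Sigma\subseteq\irr(U)$ of size $O(n)$ with the following property. For every $\rho\in\irr(G)$, some $\sigma\in\Sigma$ occurs in $\rho|_U$ with a multiplicity $m_\rho\ge1$, and
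\[d_\sigma=O(|U|/d_\rho),\qquad m_\rho=O(d_\sigma|U|/d_\rho).\]
\end{lemma}

\begin{proof}
Choose a standard parabolic subgroup $P=U_PL$ and an irreducible cuspidal representation $\lambda$ of $L$ that occurs in the $U_P$-fixed vectors of $\rho$. Then $d_\rho\le[G:P]d_\lambda=O(|U_P|d_\lambda)$. Write $|U/U_P|=q^N$.

By (D3) for $L$, we have $|W_L|d_\lambda=g(q)$, where $g=\sum_{w,\theta}\langle R_w^\theta,\chi_\lambda\rangle f_w$. By (D2), $g$ belongs to a fixed finite set of polynomials with algebraic integer coefficients. Since $\lambda$ is cuspidal, only tori that lie in no proper $F$-stable parabolic contribute, and these all have the same $F$-rank. So (D4) gives $X^Ng(1/X)=\pm g(X)$, a symmetry familiar from Alvis--Curtis duality.

If $g$ vanishes to order $a$ at zero, it therefore has degree $N-a$. Hence $d_\lambda=O(q^{N-a})$. For large $q$ the lowest term of $g$ determines the $p$-adic valuation of $g(q)$, so the $p$-part of $d_\lambda$ is $O(q^a)$. The constituents of $\lambda$ on the $p$-group $U/U_P$ have dimensions that are powers of $p$, and the least of these divides $d_\lambda$. This gives a constituent $\sigma$ of $\rho|_U$ with $d_\sigma d_\rho=O(|U|)$.

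The characters $\gamma_\sigma=\ind_U^G\chi_\sigma$ are supported on the $O(1)$ unipotent classes. For each of the $O(n)$ possible dimensions, put into $\Sigma$ a set of $O(1)$ representations of that dimension whose $\gamma_\sigma$ span all the others. If $\rho|_U$ has a constituent of a given dimension, it then has one of that dimension in $\Sigma$.

It remains to bound the multiplicity. Mackey's formula and the Bruhat decomposition give
\[\langle\gamma_\sigma,\gamma_\sigma\rangle\le|U\backslash G/U|\,d_\sigma^2=O(|T_w|d_\sigma^2).\]
By (D2), $\sum_\theta|\langle R_w^\theta,\gamma_\sigma\rangle|^2\le|W|\langle\gamma_\sigma,\gamma_\sigma\rangle$. By (D1) the $|T_w|$ terms are equal, so $|\langle R_w^\theta,\gamma_\sigma\rangle|=O(d_\sigma)$. Now restrict the sum in (D3) to the geometric class in which $\rho$ occurs. By (D2) the result is a true character that contains $\rho$ exactly $d_\rho$ times. Pairing it with $\gamma_\sigma$ gives $d_\rho m_\rho=O(|U|d_\sigma)$.
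\end{proof}

\subsection{Characters of the Sylow subgroup}

\begin{lemma}\label{lem:idem}
For every $\sigma\in\irr(U)$, the central idempotent $e_\sigma\in\C[U]$ is local, after passing to a subsequence.
\end{lemma}

\begin{proof}
If $p\to\infty$, the orbit method applies \cite{Kaz}. It says that $\chi_\sigma(u)$ is a constant multiple of $\sum_{x\in U}\psi(\log(xux^{-1}))$ for an additive character $\psi$ of the space of matrices. This function is local.

Now let $p$ be constant. It suffices to find a subgroup $H\le U$ and a linear character $\chi$ of $H$ such that $\chi$, extended by zero, is local, and $\ind_H^U\chi$ has $O(1)$ distinct constituents including $\sigma$. Indeed, the sum of the $U$-conjugates of the idempotent of $\chi$ is then local and central, and it is nonzero on exactly these constituents. Multiplying it by a polynomial in $c_U$ of degree $O(1)$ gives $e_\sigma$. To find $\chi$ we follow Boyarchenko's construction of admissible pairs \cite{Boy}, checking that it stays bounded.

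\emph{Central extensions.} For a connected unipotent group $\bH$, let $\bH^*$ be the group of classes of central extensions of $\bH$ by the complex roots of unity of $p$-power order. These are also called multiplicative local systems. A class $\cL$ is represented by a finite \'etale cover $\widetilde\bH$. If $F^*\cL=\cL$, then $F$ lifts uniquely to an endomorphism of the cover that fixes the kernel, and $\chi_\cL(h)=\tilde h^{-1}F(\tilde h)$ is a linear character of $\bH^F$. We use three facts from \cite[Section~7 and Appendix~A]{Boy}. All groups in them are connected and unipotent, and the statements not involving $F$ hold over any algebraically closed field of characteristic $p$.

\begin{enumerate}
\item[(S1)] If $\bV$ is commutative, then $F^*-1$ is onto $\bV^*$, and $\cL\mapsto\chi_\cL$ identifies its kernel with the character group of $\bV^F$. (This is Serre duality for the Lang isogeny.) If $\bV$ is a vector group, every class is given by a cover $y^p-y=\ell(x)$ with $\ell$ linear.
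\item[(S2)] If $[\bA,\bA]\le\bH\le\bA$, then $\cL\in\bH^*$ extends to $\bA$ exactly when its pullback under the commutator map $\bA\times\bA\to\bH$ is trivial. The extensions form a coset of $(\bA/\bH)^*$.
\item[(S3)] Let $\bH$ be normal in $\bJ$, let $\cL$ be $\bJ$-invariant, and let $\bZ$ be central in $\bJ/\bH$. The pullback of $\cL$ under the commutator map descends to a biextension of $\bJ/\bH\times\bZ$, equivalently a homomorphism $\beta:\bJ/\bH\to\bZ^*$. When the data are $F$-stable, $\chi_{\beta(x)}(y)=\chi_\cL([x,y])$ for $F$-fixed $x$ and $y$.
\end{enumerate}

\emph{Boundedness.} Along a nonprincipal ultrafilter, bounded sequences of varieties correspond to varieties over an ultrapower of $\overline\F_p$, which is algebraically closed. So on a subsequence, identity components, centers, images and quotients of bounded groups are bounded, and a bounded group has $O(1)$ components. An isomorphism between bounded covers is bounded, because its graph is a union of components of their fiber product. Triviality and isomorphism of bounded covers are therefore first-order conditions. It follows that stabilizers of bounded classes and the kernel of $\beta$ are bounded. It also follows, by applying (S2) over the ultrapower, that a bounded class that extends has a bounded extension. If $\bA/\bH$ is a vector group, then by (S1) all its extensions are bounded.

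\emph{Construction.} We maintain a bounded $F$-stable triple $(\bJ,\bH,\cL)$, in which $\bJ\le\mathbf U$ may be disconnected, $\bH$ is connected and normal in $\bJ$, and $\cL\in\bH^*$ is $\bJ$-invariant. We require that every irreducible representation of $\bJ^F$ over $\chi_\cL$ induce irreducibly to $U$, and that one of them, $\tau$, induce to $\sigma$. We start with $\bJ=\mathbf U$ and $\bH=1$.

Let $\bZ$ be the connected center of $\bJ^\circ/\bH$, and let $\mathbf R=(\bZ\cap\ker\beta)^\circ$. Suppose that $\mathbf R\ne1$. The last nontrivial group in the sequence $\mathbf R,\mathbf R^p,\mathbf R^{p^2},\dots$ is a vector group. Let $\bA$ be its preimage, which is $F$-stable and normal in $\bJ$. By (S2) and (S3), $\cL$ extends to $\bA$. By (S1) it has an $F$-fixed extension, and the $F$-fixed extensions correspond bijectively to the extensions of $\chi_\cL$ to $\bA^F$. Choose one, $\cL'$, whose character occurs in $\tau$, and let $\bJ'$ be its stabilizer in $\bJ$. By the bijection, $(\bJ')^F$ is the stabilizer of $\chi_{\cL'}$ in $\bJ^F$. The Clifford correspondence shows that $(\bJ',\bA,\cL')$ again meets our requirements.

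Each step raises $\dim\bH$, so $\mathbf R=1$ after $O(1)$ steps. Then $\bJ^\circ/\bH$ is commutative, since otherwise the last nontrivial term of its lower central series would lie in $\mathbf R$. So $\ker\beta$ is finite, of order $O(1)$. By (S1) and (S3), the pairing $\chi_\cL([x,y])$ on $(\bJ^\circ/\bH)^F$ has a radical of order $O(1)$. That order is the number of irreducible representations of $(\bJ^\circ)^F$ over $\chi_\cL$. Since $\bJ$ has $O(1)$ components, $\bJ^F$ also has $O(1)$ of them, and so does $U$.

Finally, $\chi_\cL$ is local. A bounded power of $F$ is a standard Frobenius map, so the cover and the lift of $F$ descend to $\mathbb K$. The descended cover is bounded, as one sees by writing it in reduced Artin--Schreier--Witt form over the affine space $\bH$. The lift of $F$ is a bounded morphism composed with a field automorphism, and the points above $\bH^F$ lie in an extension of $\mathbb K$ of bounded degree. So we can evaluate $\tilde h^{-1}F(\tilde h)$ by summing over $\tilde h$.
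\end{proof}

\subsection{Computing the intermediate representation}

To each $\rho\in\irr(G)$ assign a $\sigma$ from Lemma~\ref{lem:small}, and a pair $(w,\theta_\rho)$ such that $\rho$ occurs in $R_w^{\theta_\rho}$. Such a pair exists by (D3). By (D2), each $R_w^\theta$ has at most $|W|$ constituents. So we can split $\irr(G)$ into $O(n^3)$ \emph{batches} such that within a batch $w$ and $\sigma$ are constant, the $\theta_\rho$ are distinct, and
\[d/2<d_\rho\le d,\qquad m\le m_\rho<2m\]
for some integers $d,m$. Fix a batch and put
\[T=T_w,\qquad s=|U|/d,\qquad \mu=md_\sigma,\qquad h=\max(m,d_\sigma).\]
The batch has at most $|T|$ members. Lemma~\ref{lem:small} gives $d_\sigma=O(s)$ and $m=O(sd_\sigma)$. Since also $md_\sigma\le d$ and $d_\sigma^2\le|U|$, we have
\begin{equation}\label{eq:sizes}
s=\Omega(1),\qquad h=O(s^2),\qquad h^2=O(|U|),\qquad \mu=O(s^3).
\end{equation}

Take each $\rho$ to be unitary, and let $E_\rho=\C^{d_\sigma}\otimes\C^{m_\rho}$ be the range of $\rho(e_\sigma)$. Our basis for $\rho$ will be drawn from translates of $E_\rho$.

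\begin{lemma}\label{lem:span}
There is a disjoint union $X$ of $O(n)$ local subsets of $G$, with $|X|=O(nd/\mu)$, such that for every $\rho$ in the batch the spaces $\rho(x)E_\rho$, $x\in X$, span the space of $\rho$.
\end{lemma}

\begin{proof}
For a large prime $r$ and random $\alpha,\beta$, the set $\{g\in G:(\alpha g+\beta)\bmod r<b\}$ is local, and its membership events are pairwise independent. Choose $b$ so that its expected size is between $d/\mu$ and $2d/\mu$.

Fix $\rho$ and a subspace of dimension $k\ge1$. Let $M$ be the sum, over $g$ in the random set, of the orthogonal projections onto $\rho(g)E_\rho$, compressed to this subspace. By Schur's lemma $\mathbb E M=aI$ with $a\ge1$. Pairwise independence gives $\mathbb E\tr M^2\le(a^2+a)k$. By Cauchy--Schwarz, $\mathbb E\operatorname{rank}M\ge(ak)^2/((a^2+a)k)\ge k/2$.

So each new random set at least halves the expected codimension of the span. After $O(n)$ sets, the expected sum of the codimensions over the batch is below $1/4$. Markov's inequality, applied to this sum and to $|X|$, finishes the proof.
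\end{proof}

We keep repeated elements of $X$ as separate indices. Fix an orthonormal product basis of $E_\rho$. Among its translates by $X$, select a basis of the space of $\rho$, and let $A_\rho$ be the invertible matrix with these columns. Put $\Gamma_\rho=A_\rho^*A_\rho$.

We also need local coordinates on the endomorphisms of $E_\rho$. These come from the rank condenser of Gabizon and Raz \cite{GR}: if vectors $v_j$, indexed by distinct nonnegative integers, span a space of dimension $D$, then the vectors $\sum_jz^{ij}v_j$, $1\le i\le D$, are a basis for all but finitely many $z$. (In the Cauchy--Binet expansion of their determinant, the basis chosen greedily from the largest indices gives the unique term of highest degree.) Define the local family
\[b_{ik}=\Bigl(\sum_{u\in U}z^{iu}\,u\Bigr)\Bigl(\sum_{g\in G,\ u\in U}z^{kg}\,ugu^{-1}\Bigr)e_\sigma,\qquad 1\le i\le d_\sigma^2,\quad 1\le k\le4m^2.\]
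The first factor acts on $E_\rho$ through $\C^{d_\sigma}$. The second commutes with $U$ and acts through $\C^{m_\rho}$. Averaging over $U$ maps $\rho(\C[G])$ onto the commutant of $U$. So the $\rho(b_{ik})$ with $k\le m_\rho^2$ form a basis of $\mathrm{End}(E_\rho)$ that is the tensor product of a basis of $\C^{d_\sigma\times d_\sigma}$ and a basis of $\C^{m_\rho\times m_\rho}$.

An endomorphism $M$ of $E_\rho$ now has three descriptions: its entries, its coefficients in this basis, and its traces $\tr(M\rho(b_{ik}))$. We pass between them by applying a $d_\sigma^2\times d_\sigma^2$ matrix along one index and an $m_\rho^2\times m_\rho^2$ matrix along the other. By (\ref{eq:dense}), converting a list of endomorphisms with $\ell$ entries in total costs
\begin{equation}\label{eq:convert}
\lesssim h^4+h\ell.
\end{equation}

\begin{lemma}\label{lem:inter}
Let $\rho$ range over the batch.
\begin{enumerate}
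\item The map $f\mapsto(A_\rho^*\rho(f)A_\rho)_\rho$ has cost $\lesssim|G|$.
\item For matrices $Y_\rho$ with $b$ columns, the map $(Y_\rho)_\rho\mapsto(\Gamma_\rho Y_\rho)_\rho$ has cost $\lesssim|T|\,(h^4+hd(b+\mu))$.
\end{enumerate}
\end{lemma}

\begin{proof}
A polynomial in $c_G$ of degree less than $|W|$ separates $\rho$ from the other constituents of $R_w^{\theta_\rho}$. So there are constants $\alpha_{\rho,l}$ such that
\begin{equation}\label{eq:char}
\chi_\rho(a)=\sum_{0\le l<|W|}\alpha_{\rho,l}\sum_{t\in T}\theta_\rho(t)\,\Lambda_w(t,c_G^l\,a)\qquad\text{for all }a\in\C[G].
\end{equation}
We treat each $l$, and each of the $O(n^2)$ pairs of parts of $X$, separately.

For the first claim, consider the matrix with rows $(t,x,x',i,k)$, where $t\in T$ and $x,x'\in X$, with columns $g\in G$, and with entries
\[\Lambda_w(t,\ c_G^l\,x^{-1}g\,x'\,b_{ik}).\]
It is local, and it has $\lesssim|T|d^2=O(|G|)$ rows. Apply it to $f$ by Theorem~\ref{thm:local}, take DFTs over $T$, and combine as in (\ref{eq:char}). This yields the traces against the $b_{ik}$ of all the endomorphisms $\rho(e_\sigma x^{-1}fx'e_\sigma)$ of $E_\rho$. Their entries include those of $A_\rho^*\rho(f)A_\rho$. By (\ref{eq:convert}) and (\ref{eq:sizes}), converting to entries costs $\lesssim h^4+hd^2=O(|U|^2)$ for each $\rho$. The total is $\lesssim|T||U|^2=O(|G|)$.

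For the second claim, note that $\Gamma_\rho$ is a submatrix of the block matrix $(\rho(e_\sigma x^{-1}x'e_\sigma))_{x,x'\in X}$. So it suffices to apply that matrix. Pad $Y_\rho$ with zeros and divide its columns into $O(1+b/\mu)$ groups of size $\dim E_\rho$. Each group is a list $(M_{x'})_{x'\in X}$ of endomorphisms of $E_\rho$. Write $M_{x'}=\sum y_{\rho,x',i',k'}\,\rho(b_{i'k'})$. The traces of the result are
\[\sum_{x',i',k'}\chi_\rho(x^{-1}x'\,b_{i'k'}\,b_{ik})\;y_{\rho,x',i',k'}.\]
Regard $y$ as a function of $\theta_\rho$, equal to zero at unused characters, and take its inverse DFT over $T$. Apply the local matrix with rows $(t,x,i,k)$, columns $(t',x',i',k')$ and entries
\[\Lambda_w(t\,t'^{-1},\ c_G^l\,x^{-1}x'\,b_{i'k'}\,b_{ik}).\]
This matrix is a convolution in $t$, so a DFT over $T$ and (\ref{eq:char}) give the required traces. The matrix has $\lesssim|T|d\mu$ rows and columns, and it is used once for each group. We do the conversions before and after for all groups together. By (\ref{eq:convert}) they cost $\lesssim h^4+hd(b+\mu)$ for each $\rho$.
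\end{proof}

\subsection{Lifting to a DFT}

In the basis $A_\rho$, the matrix we want is
\[A_\rho^{-1}\rho(f)A_\rho=\Gamma_\rho^{-1}\cdot A_\rho^*\rho(f)A_\rho.\]
We can apply $\Gamma_\rho$ quickly, but we know no structure in its inverse. The next lemma shows that in the limit, a dense matrix need only be applied to a small fraction of the columns. It adapts the Krylov method for Sylvester equations \cite{Jam} to an equation that degenerates to $\Gamma Y=B$.

\begin{lemma}\label{lem:invert}
Let $\Gamma$ be invertible. The map $(B_1,\dots,B_k)\mapsto(\Gamma^{-1}B_1,\dots,\Gamma^{-1}B_k)$ is a limit of maps computed with $2(k-1)$ applications of $\Gamma$, one application of $\Gamma^{-k}$, and $2(k-1)$ linear combinations. Each operation acts on matrices of the size of a single $B_i$.
\end{lemma}

\begin{proof}
For $\eta\ne0$ compute
\[Y_1=\Gamma^{-k}\sum_{j=1}^k\eta^{j-1}\Gamma^{k-j}B_j,\qquad Y_{i+1}=\eta^{-1}(\Gamma Y_i-B_i),\]
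using Horner's rule for the sum. By induction $Y_i=\sum_{j\ge i}\eta^{j-i}\Gamma^{-(j-i+1)}B_j$, which tends to $\Gamma^{-1}B_i$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lie}]
\emph{The DFT.} For each batch, first compute the matrices $A_\rho^*\rho(f)A_\rho$. Put $b=\min(d,\lceil s^2\sqrt d\rceil)$ and split their columns into $k=\lceil d/b\rceil$ groups of at most $b$. Apply Lemma~\ref{lem:invert} to $\bigoplus_\rho\Gamma_\rho$.

By (\ref{eq:dense}), the one application of $\Gamma_\rho^{-k}$ costs $\lesssim d^2+d^{3/2}b=O(|U|^2)$ for each $\rho$. If $k=1$, there is nothing else to do. Otherwise $s^4<d$, and (\ref{eq:sizes}) gives $\mu=O(b)$ and $h^4=O(s^8)=O(s^2db)$. By Lemma~\ref{lem:inter}, the $O(d/b)$ applications of $\bigoplus_\rho\Gamma_\rho$ together cost
\[\lesssim(d/b)\cdot|T|\,s^2db=|T||U|^2.\]
Summing over the $O(n^3)$ batches, we obtain a DFT of cost $\lesssim|G|$.

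\emph{Automorphisms.} Let $\psi$ be an automorphism of $G$. The element $a=\sum_{g,x\in G}z^x\,\psi(g)xg^{-1}$ is local, and it satisfies $\psi(g)a=ag$ for all $g$. If $\rho\circ\psi$ is equivalent to $\rho$, then summing over $g$ maps $\rho(\C[G])$ onto the line of intertwiners. So $\rho(a)$ is a nonzero multiple of $V_{\rho,\psi}$ for all but finitely many $z$. Right multiplication by $a$ is a local matrix on $\C[G]$. Placing it between the inverse DFT and the DFT computes $M_\rho\mapsto M_\rho V_{\rho,\psi}$ for all such $\rho$, at cost $\lesssim|G|$.

To handle representations that are moved by automorphisms, we change bases once more. Let $\phi_1,\phi_2,\dots$ represent the $O(n)$ outer automorphism classes. Keep one $\rho$ from each orbit, and realize the other members of the orbit as representations $\rho\circ\phi_i$. The new DFT takes $O(n)$ calls to the old one. Since $G$ is perfect, a monomial automorphism $\phi$ of $\C[G]$ is an automorphism of $G$. If $\lambda=\rho\circ\phi_i$ and $\lambda^\phi=\rho\circ\phi_j$, then $V_{\lambda,\phi}=V_{\rho,\psi}$ for $\psi=\phi_i\phi\phi_j^{-1}$, which fixes the class of $\rho$. So one call to the preceding procedure for each pair $(i,j)$ suffices.
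\end{proof}

\subsection{Putting it together}

\begin{theorem}[main]\label{thm:main}
For every $\epsilon>0$ there is a constant $c_\epsilon$ such that every finite group $G$ has a generalized DFT of border complexity at most $c_\epsilon|G|^{1+\epsilon}$. The same holds for every twisted group algebra of $G$.
\end{theorem}

\begin{proof}
We claim that $\C[\widetilde S]$ is $O_\epsilon(|S|^{\epsilon/2})$-good for every nonabelian finite simple group $S$. Lemma~\ref{lem:chain} covers the alternating and classical groups whose degree or rank exceeds a constant depending on $\epsilon$. By the classification, all but finitely many of the other simple groups have universal cover $\bG^F$, for one of finitely many types. Theorem~\ref{thm:lie} covers these, and the exceptions only affect the constant.

By Lemmas~\ref{lem:abelian} and~\ref{lem:power}, every twisted group algebra of a minimal normal subgroup of a section of $G$ is $\kappa$-good, with $\kappa=O_\epsilon(|G|^{\epsilon/2}\log|G|)$. Apply Theorem~\ref{thm:normal} recursively, always to a minimal normal subgroup. There are at most $\log_2|G|$ levels, and the algebras at each level have total dimension at most $|G|$. The total cost is at most $(2\kappa+1)|G|\log_2|G|$.
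\end{proof}

\section{Arbitrary bases}

A change of bases costs $O(\sum_\rho d_\rho^{\omega+\epsilon})$. So by Theorem~\ref{thm:main}, every DFT of $G$ has border complexity $O(|G|^\epsilon\sum_\rho d_\rho^\omega)$. The next theorem, together with the trivial bound $\Omega(|G|)$, shows that for the worst bases this is tight for every group, up to the factor $|G|^\epsilon$.

\begin{theorem}\label{thm:lower}
Every finite group has a generalized DFT of border complexity at least $\frac12\sum_\rho\lfloor d_\rho/3\rfloor^\omega$. For the groups $G=\F_q\rtimes\F_q^\times$ this is $\Omega(|G|^{\omega/2})$. In particular, exponent one for these groups in arbitrary bases would imply $\omega=2$.
\end{theorem}

\begin{proof}
The DFT matrices of $G$ form an orbit $Y$ of $\prod_\rho\mathrm{GL}_{d_\rho}$, so $Y$ is smooth and irreducible. Suppose that they all have cost at most $S$. There are finitely many circuit graphs with $S$ gates, so $Y$ lies in the closure $Z$ of the set of matrices computed on one graph.

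The derivative of the computed matrix with respect to any one of the $2S$ constants has rank at most one. By generic smoothness, the tangent space at a general point of $Z$ is spanned by $2S$ matrices of rank at most one. Whitney's condition (a) holds at a general point of $Y$ \cite{Whi}. So the tangent space of $Y$ at that point lies in a limit of such spaces, and as a tensor it has border rank at most $2S$.

That tangent space consists of the maps $f\mapsto(H_\rho\rho(f)-\rho(f)H_\rho)_\rho$, and the DFT is invertible. So the bilinear map $(H,M)\mapsto(H_\rho M_\rho-M_\rho H_\rho)_\rho$ has border rank at most $2S$. Take blocks of size $\lfloor d_\rho/3\rfloor$, and restrict $H_\rho$ to block $(1,2)$ and $M_\rho$ to block $(2,3)$. What remains is a direct sum of square matrix products. The bound follows from Sch\"onhage's asymptotic sum inequality \cite[Chapter~15]{BCS}. Finally, $\F_q\rtimes\F_q^\times$ has order $q(q-1)$ and an irreducible representation of dimension $q-1$.
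\end{proof}

\section{Open problems}

The main question left is whether the limit can be removed. The usual interpolation argument is too expensive, because the degree in $\eta$ in Lemma~\ref{lem:invert} is a power of $|G|$. It would be enough to have exact circuits of size $|G|^{1+o(1)}$ for multiplication by the matrices $\Gamma_\rho^{-1}$. A second question is whether exponent one is possible with unitary representations and numerically stable circuits. A third is whether the factor $|G|^{\epsilon}$ can be replaced by a power of $\log|G|$.

\end{document}
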